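\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thh}{Theorem}[section]
\newtheorem{lem}[thh]{Lemma}
\newtheorem{cor}[thh]{Corollary}
\newtheorem{prop}[thh]{Proposition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\FB}{\overline{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dv}{\operatorname{div}}

\title{Automorphisms of affine varieties with dynamical degree one, and their rational invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Phi$ be an automorphism of an irreducible affine variety $X$ of any dimension, over an algebraically closed field of characteristic zero. We prove that $\Phi$ has dynamical degree one if and only if an iterate of $\Phi$ preserves a tower of rational fibrations and acts linearly on the fibres at each stage. It follows that such an automorphism either has a nonconstant rational invariant, or has Zariski dense orbits through all points of a dense open set. We deduce the conjecture of Bell, Rogalski and Sierra on the Dixmier--Moeglin equivalence for skew polynomial and skew Laurent rings. We also answer a question of Bonnet on automorphisms of $k^3$.
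\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic zero and an automorphism $\Phi$ of an irreducible affine $k$-variety $X$ of dimension $n$. Write $n(\Phi)$ for the transcendence degree of the field $k(X)^{\Phi}$ of rational invariants. Bonnet \cite{Bo} showed that if $n(\Phi)=n-1$ and the normalization of $X$ has only constant units, then $\Phi$ belongs to a linear algebraic group acting on $X$. He observed that with fewer invariants the growth of degrees is an obstruction. The exponential rate of this growth is the dynamical degree
$$
\lambda_1(\Phi)=\lim_{m\to\infty}(\deg\Phi^m)^{1/m}.
$$
We show that $\lambda_1(\Phi)>1$ is the only obstruction, provided linear groups are allowed to act fibrewise.

A \emph{difference field} will mean a field containing $k$, together with a $k$-automorphism $\sigma$. An extension $F\subset F'$ of difference fields is \emph{linear} if $F'=F(u_1,\dots,u_N)$ and the point $u=(1:u_1:\dots:u_N)$ of $\PP^N(F')$ satisfies
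$$
\sigma(u)=\mathsf A\,u\qquad\text{for some }\mathsf A\in GL_{N+1}(F).
$$
Geometrically, $F'$ is the function field of a subvariety of $B\times\PP^N$ on which the dynamics has the form $(b,u)\mapsto(g(b),\mathsf A(b)u)$. For instance, $(x,y,z)\mapsto(x+1,z,y+xz)$ is linear over $k(x)$, although the degrees of its iterates are unbounded.

\begin{thh}\label{main}
Let $\Phi$ be an automorphism of an irreducible affine variety $X$ over $k$. Then $\lambda_1(\Phi)=1$ if and only if there are an integer $m>0$ and subfields
$$
k=F_0\subset F_1\subset\dots\subset F_r=k(X),
$$
algebraically closed in $k(X)$ and stable under $\sigma=(\Phi^m)^*$, such that every extension $F_i\subset F_{i+1}$ is linear. In that case $\deg\Phi^j=O(j^{\,n-1})$.
\end{thh}

For $X=k^2$ this follows from the theorem of Friedland and Milnor \cite{FM}. For surfaces in general, see \cite{DF,Ab}. In higher dimension, Hu \cite{Hu} recently proved that every rational map with $\lambda_1=1$ satisfies $\deg\Phi^j=O(j^{2n-2})$. To our knowledge no classification was available, even for $X=k^3$.

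Birational maps with $\lambda_1=1$ need not be built from linear pieces. Translations of abelian varieties, Halphen twists and discrete Painlev\'e equations are counterexamples. The main point of the proof is that no such system can occur inside an affine one. It is not enough to have many regular functions: a translation of an elliptic curve lifts, with $\lambda_1=1$, to a quasi-affine $\mathbb G_m^2$-torsor over the curve.

We draw two consequences.

\begin{cor}\label{orbits}
Assume that $\lambda_1(\Phi)=1$ and $n(\Phi)=0$. Then some dense open subset of $X$ meets no proper periodic subvariety, and each of its points has a Zariski dense orbit. Moreover $X$ is birational to a rationally connected projective variety.
\end{cor}

This proves the Zariski dense orbit conjecture \cite{ABR,MS} for automorphisms of affine varieties with $\lambda_1=1$, in every dimension and over every $k$, including $\overline{\QQ}$. The conjecture is known for endomorphisms of surfaces \cite{Xi}, for birational maps of threefolds with $\lambda_1>1$ \cite{MX}, and for isotrivial systems \cite{KM}.

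A noetherian algebra satisfies the \emph{Dixmier--Moeglin equivalence} if its primitive, rational and locally closed prime ideals coincide.

\begin{cor}\label{dme}
Assume that $k$ is uncountable. Let $R$ be a finitely generated commutative $k$-algebra with an automorphism $\sigma$, and let $\mathcal A$ be $R[t;\sigma]$ or $R[t,t^{-1};\sigma]$. If $\mathcal A$ has finite Gelfand--Kirillov dimension, then it satisfies the Dixmier--Moeglin equivalence.
\end{cor}

Bell, Rogalski and Sierra proved this for $\dim R\le2$ and conjectured it in general \cite[Theorem 1.1(2) and the comment following it]{BRS}; see also \cite{BBP}.

The proof of Theorem \ref{main} has two parts. In Sections \ref{secpseudo} and \ref{secweight} we show that an indecomposable step of the tower is either linear or carries a system of weights on its divisors which drifts under $\sigma$. This part rests on Birkar's boundedness theorems. In Sections \ref{secnormal} and \ref{secmain} we use the weights to expand the regular functions on $X$ in iterated Laurent series, and we show that the drift is incompatible with the finite generation of $\OO(X)$.

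We do not settle the dense orbit conjecture for $\lambda_1>1$. Section \ref{secmarkov} shows that the fibres of the invariants can be more complicated in that case. There we give a negative answer to Bonnet's question on automorphisms of $k^3$ with $n(\Phi)=1$.

\section{Reduction to a pseudo-automorphism}\label{secpseudo}

Let $F\subset L$ be difference fields, with $L$ finitely generated of transcendence degree $d\ge1$ over $F$, and $F$ algebraically closed in $L$. Extend $\sigma$ to $\FB$. Let $H$ be a very ample divisor on a smooth projective model of $L$ over $F$, and put $H_j=\sigma^jH$. Each $H_j$ is base point free on some model, and we identify it with its pullbacks.

We call $L/F$ \emph{slow} if $H_j\cdot H^{d-1}=e^{o(|j|)}$. We call it \emph{primitive} if no intermediate field of transcendence degree strictly between $0$ and $d$ over $F$ is stable under a power of $\sigma$.

\begin{lem}\label{slow}
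If $\lambda_1(\Phi)=1$, if $\sigma$ is a power of $\Phi^*$, and if $L\subset k(X)$, then $L/F$ is slow.
\end{lem}
\begin{proof}
Since $\deg\Phi^{-j}=O((\deg\Phi^j)^{n-1})$, degrees are subexponential in both directions. Let $f\in L$. Up to a fixed factor, the degree over $F$ of the polar divisor of $\sigma^jf$ is an intersection number on a model of $X$: that of the pencil $\sigma^jf$ with $n-1$ fixed base point free divisors coming from models of $F$, $L$ and $k(X)$. It is therefore $e^{o(|j|)}$. Apply this to the affine coordinates of the model of $L$.
\end{proof}

The goal of this section is the following statement.

\begin{prop}\label{pseudo}
If $L/F$ is slow and primitive, then $\FB L$ has a $\QQ$-factorial klt projective model $S$ over $\FB$ whose set of prime divisors, viewed as valuations, is stable under $\sigma$ and under $\mathrm{Gal}(\FB/F)$.
\end{prop}

\subsection{A boundedness lemma}

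We work over $\FB$, with $\QQ$-divisors. We use freely the minimal model program for klt pairs with big boundary \cite{BCHM}. Once a very ample divisor $A$ is chosen on a variety of dimension $d$, the degree of a divisor $D$ is $D\cdot A^{d-1}$. We need the following results.

\begin{itemize}
\item[(B1)] \cite{Bi1} Terminal Fano varieties of dimension $d$ are bounded. If $(Y,B)$ is a projective $\QQ$-factorial $\epsilon$-lc pair of dimension $d$ with $A^d\le r$ and $\deg B\le r$, then $(Y,(1+t)B)$ is lc for some $t=t(d,r,\epsilon)>0$.

\item[(B2)] \cite[Theorem 1.3]{Bi2} Let $(Y,B)$ be a projective $\epsilon$-lc pair of dimension $d$. Let $g:Y\to Z$ be a contraction, possibly birational, with $-K_Y$ big over $Z$ and $K_Y+B\sim_\QQ g^*D$. Let $A_Z$ be very ample, with $A_Z^{\dim Z}\le r$ and $A_Z-D$ ample. Then $Y$ has a very ample divisor $A$ such that $A^d$ and $\deg g^*A_Z$ are bounded in terms of $d,r,\epsilon$. (Apply the cited theorem after adding to $B$ half of a general member of $g^*|A_Z|$.)

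\item[(B3)] \cite{Bi3,Am} Let $(Y,B)$ be a projective $\epsilon$-lc pair of dimension $d$, and $\pi:Y\to Z$ a contraction with $-K_Y$ big over $Z$ and $K_Y+B\sim_\QQ0$ over $Z$. Then $K_Y+B\sim_\QQ\pi^*(K_Z+\Delta)$, where $(Z,\Delta)$ is $\epsilon_1$-lc and $\epsilon_1=\epsilon_1(d,\epsilon)>0$. On each model of $Z$, the crepant boundary of $(Z,\Delta)$ is the discriminant plus an effective representative of the moduli part. The moduli part depends only on the generic fibre, up to crepant equivalence.

\item[(B4)] In a bounded family of normal polarized varieties, there is a constant $c$ such that $c(\deg D)A-D$ is nef for every pseudoeffective $\QQ$-Cartier divisor $D$.
\end{itemize}

The last fact is elementary. An effective $D$ is contained in a hypersurface section of degree $\deg D$, so its pullback to a bounded resolution has degree $O(\deg D)$. On a smooth projective variety, a prime divisor of degree $e$ is cut out by forms of degree $e$, which gives the claim on the resolution. Finally, by noetherian induction every curve has a lift on which the two polarizations have bounded ratio.

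By a \emph{family} we mean a family of smooth projective curves $C$ with a dominant rational map to a variety, nonconstant on the general member. A normal projective model is \emph{adapted} to the family if the general $C$ avoids any prescribed closed subset of codimension two.

Adapted smooth models exist. Indeed, only finitely many horizontal divisors of the total space of the family are mapped into codimension two, and it suffices to extract the divisorial valuations they induce. A model above an adapted one is adapted. The numbers $K\cdot C$ and $H_j\cdot C$ do not depend on the adapted model.

A family on $Y$ is \emph{positive} if $-K_Z\cdot C\ge1$ for every dominant map $Y\dashrightarrow Z$ that does not contract $C$, where $Z$ is adapted to the image family. A set of families \emph{generates} if the only rational functions constant along all of them are the constants.

The induction in the next lemma is modelled on the boundedness proofs for rationally connected Calabi--Yau pairs in \cite{DS,Bi3}.

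\begin{lem}\label{bounded}
Given $d$ and $0<\epsilon<1$, there are $\delta_0,\epsilon',r>0$ with the following property. Let $(Y,B)$ be a projective $\QQ$-factorial $\epsilon$-lc pair of dimension $d$, with $N=K_Y+B$ pseudoeffective, and let $0<\delta\le\delta_0$. Assume that $Y$ is adapted to a finite generating set of positive families, each satisfying $N\cdot C\le\delta$.

Then there is a birational contraction $Y\dashrightarrow Y'$, with $Y'$ projective and $\QQ$-factorial, and a very ample divisor $A$ on $Y'$, such that $A^d\le r$, the pair $(Y',B')$ is $\epsilon'$-lc, and $\deg N'\le r\delta$. Here primes denote pushforwards. Moreover, every minimal model of $(Y,B)$ has Picard number at most $r$.
\end{lem}

\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial. Constants denoted $c$ depend only on $d$ and $\epsilon$.

\emph{Step 1: a fibration.} For the first assertion, we may add a small general ample divisor to $B$. Then $B$ and $N$ are big and $N\cdot C\le2\delta$. Let $x$ be the largest number such that $N_1=N-xB$ is pseudoeffective. It is rational. Since $B\cdot C\ge-K_Y\cdot C\ge1$ and $N_1\cdot C\ge0$, we have $x\le2\delta$. Put $B_1=(1-x)B$.

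The divisor $N_1=K_Y+B_1$ is not big. Let $Y\dashrightarrow Z_0$ be its Iitaka fibration, with $Z_0$ smooth and adapted to the families that are not contracted. Take a log resolution $W\to Y$ which maps to $Z_0$. As boundary on $W$, take the strict transform of $B_1$ plus all exceptional divisors with coefficient $1-\epsilon/2$. Its log canonical divisor is the pullback of $N_1$ plus an exceptional divisor whose coefficients are all at least $\epsilon/2$.

Let $(Y^\sharp,B^\sharp)$ be a good minimal model of this pair over $Z_0$, and $\pi:Y^\sharp\to Z$ its ample model over $Z_0$. Then $Z\to Z_0$ is birational. By (B3),
$$
K_{Y^\sharp}+B^\sharp\sim_\QQ\pi^*(K_Z+\Delta),
$$
with $(Z,\Delta)$ an $\epsilon_1$-lc pair. The divisor $K_Z+\Delta$ is pseudoeffective. It has degree at most $2\delta$ on the noncontracted families, because $C$ avoids the exceptional divisors of $W\to Y$ and the minimal model program only decreases the log canonical divisor. These families are positive and generate on $Z$.

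By induction, applied to a small $\QQ$-factorialization of $Z$, there is a birational contraction $Z\dashrightarrow Z'$ with $Z'$ bounded, $(Z',\Delta')$ an $\epsilon_2$-lc pair, and $\deg(K_{Z'}+\Delta')\le c\delta$. By (B4), $c\delta A_{Z'}-(K_{Z'}+\Delta')$ is nef for a larger $c$.

\emph{Step 2: a bounded model.} Take a log resolution of $(Y^\sharp,B^\sharp)$ which maps to $Z'$. Give the exceptional divisors the coefficient $1-\epsilon/4$, and let $g:(Y',B^+)\to Z'$ be a good minimal model over $Z'$. Outside a subset of codimension two in $Z'$, this pair is crepant to $(Y^\sharp,B^\sharp)$. Its ample model over $Z'$ is birational to $Z'$. The negativity lemma on that ample model gives
$$
K_{Y'}+B^{++}\sim_\QQ g^*(K_{Z'}+\Delta')
$$
for some $B^{++}\ge B^+$ which differs from $B^+$ only over a subset of codimension two.

The pairs $(Y',B^{++})$ and $(Y^\sharp,B^\sharp)$ have the same moduli part, and the same discriminant on $Z'$. So on every model of $Z'$, the discriminant of $(Y',B^{++})$ is at most the crepant boundary of $(Z',\Delta')$. By the definition of the discriminant, every vertical divisorial valuation has log discrepancy at least $\epsilon_2$ for $(Y',B^{++})$. The horizontal ones have log discrepancy at least $\epsilon/4$. Since $B^{++}$ is big, (B2) applies. Thus $Y'$ is bounded and
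$$
\deg(K_{Y'}+B^+)\le c\delta.
$$

\emph{Step 3: conclusion.} Call a prime divisor of $Y'$ new if it is exceptional over $Y$ or over $Y^\sharp$. By the choice of coefficients, $K_{Y'}+B^+$ is the sum of a pseudoeffective divisor and $\epsilon/4$ times all the new divisors. If $c\delta_0<\epsilon/4$, there are therefore no new divisors. Hence $Y\dashrightarrow Y'$ is a birational contraction and $B^+=B_1'$.

The degree of $B_1'=N_1'-K_{Y'}$ is bounded. By (B1), $(Y',(1+t)B_1')$ is lc for a uniform $t>0$. For small $\delta_0$ we have $B'\le(1+t/2)B_1'$. By convexity $(Y',B')$ is then $\epsilon'$-lc for a uniform $\epsilon'$. Also $\deg N'=\deg N_1'+x\deg B'\le c\delta$.

Finally, let $Y_{\min}$ be a minimal model of $(Y,B)$. By the negativity lemma, the pullback of $N'$ dominates the pullback of the nef log canonical divisor of $Y_{\min}$. So every prime divisor of $Y_{\min}$ has log discrepancy at most $1$ for $(Y',B')$. A $\QQ$-factorial crepant model of $(Y',B')$ that extracts all such divisors is bounded, by (B2) and (B4). It admits a birational contraction to $Y_{\min}$, which bounds the Picard number.
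\end{proof}

\subsection{Proof of Proposition \ref{pseudo}}

Let $\Lambda$ be a big semiample divisor on a smooth model, defined over $F$, with $K+\Lambda$ big. Represent $\Lambda$ by a general member with small coefficients, so that the pair is terminal and $\frac12$-lc. Let $\SSS(\Lambda)$ be the set of prime divisors of a minimal model of this pair.

These are exactly the divisorial valuations $E$ along which $K+\Lambda$ has asymptotic order of vanishing zero, computed on any smooth model carrying $E$ and $\Lambda$. Hence $\SSS(\Lambda)$ is independent of the model and Galois stable, and $\sigma\SSS(\Lambda)=\SSS(\sigma\Lambda)$. It can only grow when a nef divisor is added to $\Lambda$, and each added element raises the Picard number of the minimal model by one. It suffices to find $\Lambda$ such that $\SSS(\Lambda)$ is stable under $\sigma$.

\medskip\noindent\emph{First case: $K$ is pseudoeffective.} As $t\to0$, the sets $\SSS(tH)$ decrease and therefore stabilize. The stable set consists of the valuations along which $K$ has asymptotic order zero. It is a birational invariant, so it is stable under $\sigma$.

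\medskip\noindent\emph{Second case: $K$ is not pseudoeffective.} By \cite{JLR}, every terminal Fano variety $G$ contains in its smooth locus a curve $C$ such that all quotients of $T_G|_C$ have slope greater than $2g(C)$. By (B1) and noetherian induction, we can arrange $-K_G\cdot C\le b$ whenever $\dim G\le d$, with $b$ depending only on $d$.

Take $\delta_0$ and an integer $r$ from Lemma \ref{bounded}, for $\epsilon=\frac12$. Fix a rational number $\theta>1$ with $(\theta^{r+d+2}-1)b\le\delta_0$, and put
$$
\Lambda_J=\sum_{|j|\le J}\theta^{-|j|}H_j.
$$
The divisors $\theta\Lambda_{J+1}-\sigma^{\pm1}\Lambda_J$ are nef. By slowness and Siu's inequality, $e^{o(|j|)}H-H_j$ is pseudoeffective. So we can fix $J$ such that $\theta\Lambda_J-\Lambda_{J+r+d}$ is pseudoeffective.

Let $a>0$ be the least number such that $K+a\Lambda_J$ is pseudoeffective. Take a good minimal model of this pair, and run the $K$-minimal model program over its ample model. We obtain a terminal Mori fibre space $Y\to T$ on whose fibres $K+a\Lambda_J$ is numerically trivial. Take $C$ as above in a general fibre $G$. Its deformations form a family adapted to $Y$, with
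$$
a\Lambda_J\cdot C=-K\cdot C\le b.
$$

This family is positive. Indeed, $T_Y|_C$ is an extension of a trivial bundle by the ample bundle $T_G|_C$. If $Y\dashrightarrow Z$ is dominant and does not contract $C$, then $T_Y|_C\to T_Z|_C$ is generically surjective and is nonzero on $T_G|_C$. Its image has positive degree, hence so does $T_Z|_C$.

Let $L_j\subset L$ be the field of functions constant along $C,\sigma C,\dots,\sigma^jC$. These fields are algebraically closed in $L$, they decrease, and $L_0\ne L$. So $L_j=L_{j+1}$ for some $j<d$. Then $L_j$ is stable under $\sigma$, and $L_j=F$ by primitivity. Consequently the families $\sigma^jC$ with $0\le j\le d$, together with their Galois conjugates, generate over $\FB$.

Put $\Lambda^{(i)}=a\theta^{i+1}\Lambda_{J+i}$ for $0\le i\le r$. Each $K+\Lambda^{(i)}$ is big. For $0\le j\le d$ we have
$$
\Lambda_{J+r}\cdot\sigma^jC\le\theta^{d}\Lambda_{J+r+d}\cdot C\le\theta^{d+1}\Lambda_J\cdot C,
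$$
and therefore
$$
(K+\Lambda^{(r)})\cdot\sigma^jC\le(\theta^{r+d+2}-1)b\le\delta_0.
$$
The same holds for the conjugate families. By Lemma \ref{bounded}, applied on a smooth adapted model, the minimal model of $K+\Lambda^{(r)}$ has Picard number at most $r$. So two consecutive terms of the chain $\SSS(\Lambda^{(0)})\subset\dots\subset\SSS(\Lambda^{(r)})$ are equal. Since $\sigma^{\pm1}\SSS(\Lambda^{(i)})\subset\SSS(\Lambda^{(i+1)})$, that common term is stable under $\sigma$. \qed

\section{Weighted difference fields}\label{secweight}

Let $\sigma$ act on $\QQ^2$ by $\sigma(a,b)=(a,a+b)$, and put
$$
\Pi=\{(a,b):a>0\}\cup\{(0,0)\}.
$$
A \emph{weighted field} is a difference field $\Omega$ with a nonempty set of inequivalent discrete valuations $\ord_E:\Omega^*\to\QQ$, trivial on $k$, called \emph{places}. Each place has a weight $c(E)=(\alpha(E),\beta(E))\in\QQ^2$ with $\alpha(E)>0$. We require that:
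\begin{itemize}
\item $\sigma$ permutes the places, with $\ord_{\sigma E}(\sigma x)=\ord_E(x)$ and $c(\sigma E)=\sigma c(E)$;
\item for $x\in\Omega^*$, almost all $\ord_E(x)$ vanish and $\sum_E\ord_E(x)c(E)=0$.
\end{itemize}
Here and below, ``almost all'' means all but finitely many. \emph{Every place has an infinite orbit}, since $\alpha(E)>0$.

A divisor is a finite $\QQ$-combination of places. We extend $c$ linearly to divisors and call $c(D)$ the class of $D$. Effective divisors have class in $\Pi$. A weighting for $\sigma$ gives one for $\sigma^m$, on dividing $\beta$ by $m$.

\begin{prop}\label{dichotomy}
Let $L/F$ be slow and primitive. After replacing $\sigma$ by a power, either $L/F$ is linear or $L$ is a weighted field.
\end{prop}

\begin{proof}
Take $S$ from Proposition \ref{pseudo}. Call a divisor on $S$ rational if it is Galois invariant. Suppose that a big rational divisor $M$ satisfies $\sigma M\sim_\QQ M$. By Hilbert's Theorem 90, for divisible $m$ the space $\{f\in L:\dv f+mM\ge0\}$ is stable under $\sigma$ up to a factor in $L^*$. Its ratios generate $L$, so $L/F$ is linear.

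The action of $\sigma$ on $N^1(S)$ preserves a lattice and the effective classes. Its powers grow subexponentially, by slowness. So after passing to a power, $\sigma=\exp\nu$ on $N^1(S)$, with $\nu$ nilpotent. Let $\gamma$ be the degree with respect to an ample divisor.

\medskip\noindent\emph{First case: $\nu\ne0$.} Let $l$ be maximal with $\gamma\circ\nu^l\ne0$. We have $l\ge1$, since effective classes of given degree form a bounded set. Put $\alpha=\gamma\circ\nu^l$ and $\beta=\gamma\circ\nu^{l-1}$. Then $\alpha\circ\sigma=\alpha$ and $\beta\circ\sigma=\alpha+\beta$.

For $D$ effective, $\gamma(\sigma^mD)$ is a polynomial in $m$ which is nonnegative on $\ZZ$, so it has even degree. Hence $l$ is even, $\alpha(D)\ge0$, and $\alpha(D)=0$ implies $\beta(D)=0$. Take as places the Galois orbits $E$ of prime divisors with $\alpha(E)>0$. The omitted orbits have weight zero, so the product formula holds.

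\medskip\noindent\emph{Second case: $\nu=0$.} If the irregularity is zero, every big rational divisor satisfies $\sigma M\sim_\QQ M$. If $L$ is of general type, its pluricanonical forms show that $L/F$ is linear.

Otherwise, primitivity implies first that the Albanese map is generically finite, and then that the Kodaira dimension is zero. By \cite{Ka}, $L$ is the function field of a torsor under an abelian variety. The first case in the proof of Proposition \ref{pseudo} shows that $S$ is this torsor. For $x\in S(\FB)$, let $\iota_x$ be the symmetry $y\mapsto2x-y$.

Suppose that a rational divisor $M\not\equiv0$ satisfies $\sigma M\sim M$. The identity component of the group of translations fixing the linear equivalence class of $M$ is stable under $\sigma$. It is trivial by primitivity. So the set of $x$ with $\iota_x^*M\sim M$ is finite and nonempty. It is stable under $\sigma$ and Galois. For $A$ rational and ample, consider $\sum_x(A+\iota_x^*A)$, summed over this set. Its linear equivalence class depends only on the numerical class of $A$, so it is fixed by $\sigma$. Thus $L/F$ is linear.

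If there is no such $M$, put $\alpha=\gamma$. On rational $\QQ$-divisors modulo $\QQ$-linear equivalence, $\alpha$ vanishes on the kernel of $\sigma-1$. So there is a linear form $\beta$ with $\beta\circ(\sigma-1)=\alpha$. Take all Galois orbits of prime divisors as places.
\end{proof}

\subsection{Regular difference modules}

Let $\Omega$ be weighted, with valuation rings $\OO_E$. A \emph{difference module} is a finite-dimensional $\Omega$-vector space $V$ with a bijective semilinear map $\sigma$. Fix a basis. We call $V$ \emph{regular} if there is a finite set $\Sigma$ of places such that, for all $m\in\ZZ$, the matrix of $\sigma^m$ lies in $GL(\OO_E)$ whenever $E\notin\Sigma$ and $\sigma^{-m}E\notin\Sigma$. This does not depend on the basis.

Because orbits are infinite, a regular module has unique $\OO_E$-lattices $V_E$ such that $\sigma V_E=V_{\sigma E}$ and almost all $V_E$ are spanned by the given basis. They define orders $\ord_E$ on $V$. Subquotients, duals and tensor products of regular modules are regular.

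\emph{An equivariant linear map between regular modules preserves the lattices at every place.} Indeed it does so at almost all places, and the set of exceptions is stable under $\sigma$.

For a line $\ell=\Omega v\subset V$, not necessarily stable, put
$$
\deg\ell=\sum_E\ord_E(v)c(E).
$$
Put $\deg V=\deg(\det V)$. We have $\deg\sigma\ell=\sigma\deg\ell$, so $\deg V$ has the form $(0,w)$. A nonzero map $\ell\to\ell'$ that preserves lattices gives $\deg\ell'-\deg\ell\in\Pi$.

\begin{lem}\label{simple}
Let $V$ be a simple regular module and $\mu=\deg V/\dim V$. Then $m\mu-\deg\ell\in\Pi$ for every line $\ell\subset\Sym^mV$.
\end{lem}

\begin{proof}
The module $V$ generates a Tannakian category over $\kappa=\Omega^\sigma$, which is semisimple since the characteristic is zero \cite{De}. Over $\overline\kappa$ it is the category of representations of a reductive group $G$. By taking norms, the second coordinate of $\deg$ extends to a Galois invariant homomorphism from the characters of $G$ to $\QQ$.

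This homomorphism corresponds to a unique rational cocharacter of the centre of $G$. We thus obtain a $\QQ$-grading of the category, defined over $\kappa$, whose trace on each object is the second coordinate of its degree. The simple module $V$ is homogeneous. Hence every simple summand $N$ of $\Sym^mV$ satisfies $\deg N=qm\mu$, where $q=\dim N$.

Projecting to a suitable $N$, we may assume that $\ell\subset N$. By simplicity, $\ell,\sigma\ell,\dots,\sigma^{q-1}\ell$ span $N$. Taking their exterior product gives
$$
qm\mu-\sum_{j<q}\sigma^j\deg\ell\in\Pi.
$$
So either the first coordinate of $\deg\ell$ is negative, or it is zero and $\deg\ell=m\mu$.
\end{proof}

An \emph{extension} of weighted fields $\Omega\subset\Omega'$ is an extension of difference fields with the following two properties. Every place of $\Omega'$ is trivial on $\Omega$ or restricts to a place of $\Omega$. Each place $E$ of $\Omega$ has finitely many places above it, of total weight $c(E)$. Extensions preserve classes of divisors and regularity of modules.

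We call $\Omega$ \emph{closed} if every regular module is a direct sum of modules of rank one, and every regular module of rank one and degree zero is trivial.

\begin{lem}\label{closure}
Every weighted field $\Omega$ has a closed extension. Moreover:
\begin{enumerate}
\item[(i)] a finite extension of the difference field $\Omega$ is an extension of weighted fields, and so is $\Omega(x)$ with $x$ transcendental and $\sigma x=x$;
\item[(ii)] given a divisor $D$, there is an extension in which $(\sigma-1)^2D$ is principal and the coefficients of all $\sigma^jD$ lie in the value groups.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be regular and let $\mu\in\QQ^2$ be fixed by $\sigma$. Let $\Omega'$ be the field of ratios of homogeneous elements of equal degree in $\Sym V$. Extend each $\ord_E$ to $\Omega'$ by the Gauss valuation of $V_E$, with the same weight. To an irreducible $P\in\Sym^mV$, attach the weight
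$$
c(P)=m\mu-\deg(\Omega P).
$$
The product formula and the equivariance of weights hold by construction. If all $c(P)$ lie in $\Pi$, we add as places those $P$ with $c(P)\ne0$, and obtain an extension of weighted fields. We use this in two cases.

(a) The module $V$ is simple and $\mu=\deg V/\dim V$. Lemma \ref{simple} gives $c(P)\in\Pi$. Over $\Omega'$, the module $V$ has a quotient of rank one.

(b) There is an exact sequence $0\to\Omega e\to V\to\ell\to0$, with $\sigma e=e$ and $\ell$ of rank one and degree $(0,w)$. Either the sequence is nonsplit or $w=0$. We take $\mu=0$, so that $c(e)=0$.

Complete $e$ to a basis $e,x$, and let $\bar x$ be the image of $x$ in $\ell$. Any other irreducible form can be normalized as $P=x^m+px^{m-1}e+\cdots$. Projection to $\ell^{\otimes m}$ gives $c(P)=\eta-(0,mw)$ with $\eta\in\Pi$. This lies in $\Pi$ if $\eta\ne0$ or $w=0$.

Suppose that $\eta=0$ and that the sequence is nonsplit. Then $\ord_EP=m\ord_E\bar x$ for all $E$. Differentiating $m-1$ times in $x$, we get $\ord_E(x+pe/m)\ge\ord_E\bar x$. So there is a linear section $\ell\to V$ which preserves all lattices. Its difference with its $\sigma$-conjugate is a nonzero map $\ell\to\Omega e$ which preserves lattices. This forces $w=0$. Thus $c(P)\in\Pi$ in all cases.

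Over $\Omega'$, the map $v\mapsto v/e$ splits the sequence. For $V=\Omega\oplus\ell$ with $\deg\ell=0$, it trivializes $\ell$.

In (a) and (b), each old place has a unique extension, with the same weight and value group. So the union of a chain of such extensions is a weighted field. Every regular module over the union descends to some stage. Iterating (a) and (b) transfinitely, we obtain a field over which simple regular modules have rank one, extensions between them split, and those of degree zero are trivial. This field is closed.

For (i), in a finite extension divide $c(E)$ among the places above $E$ in proportion to the local degrees. The product formula follows by taking norms. Adjoining a constant is case (b) with $V=\Omega\oplus\Omega$.

For (ii), adjoin indeterminates $y_j$, $j\in\ZZ$, with $\sigma y_j=y_{j+1}$. Use the Gauss valuations for which $y_j$ has divisor $\sigma^j(\sigma-1)^2D$, which has class zero. Give an irreducible polynomial $P$ the weight $-\sum_E\ord_E(P)c(E)$. Comparison with one monomial of $P$ shows that this weight lies in $\Pi$. The valuations remain discrete. Along an orbit of places, the coefficients of $D$ form a finitely supported sequence, so they are integral combinations of their second differences. Hence they lie in the new value groups.
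\end{proof}

\section{Normal forms for regular difference modules}\label{secnormal}

Let $\Omega$ be weighted. Divisors of class $(1,0)$ exist, because $c(E)$ and $c(\sigma E)$ span $\QQ^2$. By Lemma \ref{closure}, after an extension we may assume the following:
\begin{itemize}
\item $\Omega$ is closed;
\item $D$ is a divisor of class $(1/e,0)$, for an integer $e\ge1$, whose translates have coefficients in the value groups;
\item $u\in\Omega^*$ satisfies $\dv u=(\sigma-1)^2D$.
\end{itemize}
Put $D'=(\sigma-1)D$, which has class $(0,1/e)$. Extend $\sigma$ to $\Omega((z))((s))$ by
$$
\sigma z=uz,\qquad\sigma s=zs.
$$
Define the divisor of a monomial $pz^js^i$ to be $\dv p+jD'+iD$. It has class $(i/e,j/e)$, and its formation commutes with $\sigma$.

Let $\OO_{1,E}\subset\Omega((z))$ and $\OO_{2,E}\subset\Omega((z))((s))$ be the rings of series all of whose monomials have nonnegative order at $E$. After rescaling $z$ and $s$, they are $\OO_E((z))$ and $\OO_E((z))((s))$. In particular they are principal ideal domains.

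Put $\KK_0=\Omega$ and $\OO_{0,E}=\OO_E$. For $i=1,2$, let $\KK_i$ be the set of series which lie in $\OO_{i,E}$ for almost all $E$, and in $\Frac\OO_{i,E}$ for all $E$. It is a difference field, because the leading monomial of a nonzero series is a unit at almost all places. The coefficients in $s$ of an element of $\KK_2$ belong to $\KK_1$.

We define regular modules over $\KK_i$ as before, using the rings $\OO_{i,E}$. Their lattices $V_E$ are $\OO_{i,E}$-spans of bases of $V$. Equivariant maps again preserve all these lattices.

An \emph{enlargement} is a finite succession of two operations. The first replaces $\Omega$ by a closed extension. The second replaces $D$ by $D/e'$, for an integer $e'\ge1$, after a closed extension provided by Lemma \ref{closure}.

In the second operation, let $u_1,z_1,s_1$ be the new data. The old series embed in the new ones by $z\mapsto pz_1^{e'}$ and $s\mapsto p's_1^{e'}$, where
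$$
\sigma p/p=u/u_1^{e'},\qquad\sigma p'/p'=p.
$$
These equations are solvable because the field is closed and the right sides have zero divisor. The divisors of $p$ and $p'$ are $\sigma$-invariant, hence zero. So an enlargement gives embeddings $\KK_i\to\KK_i'$ which preserve regularity.

\begin{lem}\label{lift}
Let $(i,t)$ be $(1,z)$ or $(2,s)$. Let $V$ be a regular $\KK_i$-module, with a lattice $V^+$ for the $t$-adic valuation such that $\sigma V^+=V^+$. Then the quotients $V^+/t^mV^+$ are regular $\KK_{i-1}$-modules. If they are all semisimple, then $V\simeq(V^+/tV^+)\otimes\KK_i$.
\end{lem}

\begin{proof}
Regularity is read off in a basis of $V^+$. The lattice of $V^+/t^mV^+$ at $E$ is the image of the $t$-adically integral part of $V_E$. This holds for almost all $E$, hence for all $E$ by equivariance.

Put $N=V^+/tV^+$. By semisimplicity we can choose compatible equivariant sections $N\to V^+/t^mV^+$. They preserve lattices at every place. So their limit maps $N_E$ into $V_E$ for every $E$, and is therefore defined over $\KK_i$. It induces the required isomorphism.
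\end{proof}

We recall the slope decomposition over $\Omega((z))$, on which $\sigma$ is an isometric automorphism \cite[\S14.4]{Ke}. Every difference module is a direct sum of pure modules with rational slopes. A pure module of integral slope $q$ has a lattice $M^+$ with $\sigma M^+=z^qM^+$. The next lemma is an analogue of Katz's slope filtration theorem \cite{Kz}. Here the weights prevent the slopes from jumping at any place.

\begin{lem}\label{slopes}
Let $M$ be a regular $\KK_1$-module with integral slopes. Then $M$ is a direct sum of modules $\ell\otimes\KK_1s^q$, where $\ell$ is a regular $\Omega$-module of rank one and $q\in\ZZ$.
\end{lem}

\begin{proof}
The module $\KK_1s^q$ is regular of slope $q$. After twisting, we may assume that the least slope of $M$ is zero. Write the completion of $M$ as $M_0\oplus M_1$, with $M_0$ of slope zero and $M_1$ of positive slopes. Choose an $\Omega[[z]]$-lattice $M^+=M_0^+\oplus M_1^+$ such that $\sigma M_0^+=M_0^+$ and $\sigma M_1^+\subset zM_1^+$.

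Put $M_E^+=M_E\cap M^+$. After rescaling $z$, this is a reflexive module over the two-dimensional regular local ring $\OO_E[[z]]$, so it is free. It spans $M^+$. For almost all $E$ it is spanned by one fixed basis of $M^+$, chosen in $M$. We have $\sigma M_E^+\subset M_{\sigma E}^+$.

Let $N_E$ be the image of $M_E^+$ in $N=M^+/(zM^++M_1^+)$. The map $\sigma$ is bijective on $N$, and $\sigma N_E\subset N_{\sigma E}$. For a generator $v$ of $\det N$, this gives $\ord_{\sigma E}(\sigma v)\ge\ord_E(v)$. By the product formula, the two sides have the same sum with the positive weights $\alpha(E)$. So equality holds everywhere, and
$$
\sigma N_E=N_{\sigma E}\qquad\text{for all }E.
$$

Now work modulo $z^m$, where $\sigma^m$ kills $M_1^+$. The module $\sigma^mM^+_{\sigma^{-m}E}$ lies in $M_E^+\cap M_0^+$ and surjects onto $N_E$. Lifts of a basis of $N_E$ taken in it are part of a basis of $M_E^+$, and they form a basis of $M_0^+$. They therefore span $P_E=M_E^+\cap M_0^+$.

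The map $\sigma^m:M_E^+\to P_{\sigma^mE}$ is an isomorphism on $P_E$, by Nakayama's lemma. Its kernel is $M_E^+\cap M_1^+$. Thus the projector onto $M_0$ preserves $M_E^+$ modulo $z^m$.

This holds for all $m$ and all $E$, so the projector is defined over $\KK_1$. Since $\Omega$ is closed, Lemma \ref{lift} applies to the summand of slope zero. We conclude by induction on the rank.
\end{proof}

\begin{prop}\label{trivial}
Every regular $\KK_2$-module becomes trivial after an enlargement.
\end{prop}

\begin{proof}
Fix a basis of the module $V$. For each place $E$, choose a nonzero $q_E\in\OO_{2,E}$ which clears the denominators of a change of basis to $V_E$ and of its inverse. We can take $q_E=1$ for almost all $E$. Let $m_E\ge0$ be the order at $E$ of the leading monomial of $q_E$.

If $x$ is a nonzero entry of the matrix of $\sigma^m$, then
$$
q_E\,\sigma^m(q_{\sigma^{-m}E})\,x\in\OO_{2,E}\qquad\text{for all }E.
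$$
So the leading monomial $pz^js^i$ of $x$ has order at least $-m_E-m_{\sigma^{-m}E}$ at $E$. Summing with the weights $\alpha(E)$, we get
$$
i/e\ge-2\sum_E\alpha(E)m_E.
$$
This bound is independent of $m\in\ZZ$. Hence the translates of any $s$-adic lattice generate a $\sigma$-stable lattice $V^+$.

After an enlargement, the slopes of $V^+/sV^+$ are integers. So are the slopes of all $V^+/s^mV^+$. These modules are semisimple by Lemma \ref{slopes}. By Lemma \ref{lift}, $V$ is then a direct sum of modules $\ell\otimes\KK_2$, with $\ell$ regular of rank one over $\Omega$.

After a second enlargement, each $\ell$ has degree $(0,j/e)$ for an integer $j$. This is also the degree of $\Omega z^j$. Since $\Omega$ is closed, $\ell\simeq\Omega z^j$. Hence $\ell\otimes\KK_2$ is trivial.
\end{proof}

\section{Proof of the main theorem}\label{secmain}

Suppose first that a linear tower exists. We may assume that its inclusions are strict, so $r\le n$. In each step we have
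$$
\sigma^j(u)=\sigma^{j-1}(\mathsf A)\cdots\sigma(\mathsf A)\mathsf A\,u.
$$
By induction on $i$, the degree of $\sigma^jf$ is $O(j^{\,i-1})$ for every $f\in F_i$. So $\deg\Phi^j=O(j^{\,n-1})$ and $\lambda_1(\Phi)=1$.

Conversely, assume that $\lambda_1(\Phi)=1$. Choose a chain $k=F_0\subsetneq\dots\subsetneq F_r=k(X)$ of maximal length, among chains of subfields algebraically closed in $k(X)$ and stable under some power of $\Phi^*$. Each step is primitive, and is slow by Lemma \ref{slow}. By Proposition \ref{dichotomy}, there is a power $\sigma$ of $\Phi^*$ such that, for each $i$, either $F_{i+1}/F_i$ is linear or $F_{i+1}$ is weighted.

Suppose that some step is not linear, and let $L$ be the upper field of the \emph{highest} such step. Then $L$ is weighted, and $k(X)$ is obtained from $L$ by linear extensions. Let $\Omega\supset L$ and $\KK_2$ be as in Section \ref{secnormal}, and put $R=\OO(X)$. We will embed $k(X)$ in $\KK_2$ and derive a contradiction.

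Let $\Gamma=\bigcap_E\OO_{2,E}$. Every monomial $pz^js^i$ of an element of $\Gamma$ has an effective divisor. Therefore:
\begin{equation}\label{global}
\text{either }i>0,\text{ or }i=j=0\text{ and }\dv p=0.
\end{equation}
Moreover,
\begin{equation}\label{drift}
\text{for }m\in\ZZ,\quad\sigma^m(pz^js^i)\in\Omega^*z^{j+mi}s^i.
\end{equation}
A $\sigma$-fixed element of $\KK_2$ lies in almost all $\OO_{2,E}$, hence in $\Gamma$. By \eqref{global} and \eqref{drift}, it reduces to its constant term. So the fixed field of $\KK_2$ is $\kappa=\Omega^\sigma$.

\subsection{Expansion in series}

\begin{lem}\label{embed}
After an enlargement, the inclusion $L\subset\Omega$ extends to an embedding of difference fields $k(X)\to\KK_2$.
\end{lem}

\begin{proof}
Suppose that $F=F_j\supset L$ is already embedded. Let $F'=F_{j+1}=F(u)$, with $\sigma(u)=\mathsf Au$. We may assume that the coordinates of $u$ are linearly independent over $F$. Write $u=(p_0:\dots:p_N)$ with $p_i\in R$.

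Let $V$ be the difference module over $F$ with matrix $\mathsf A$, and let $\mathsf A_m$ be the matrix of $\sigma^m$. Put
$$
W=\Sym^{N+1}V\otimes(\det V)^{-1}.
$$
We claim that $W\otimes_F\KK_2$ is regular. This is where we use that $\Phi$ is an automorphism.

The algebra $FR\subset k(X)$ is geometrically integral over $F$. By generic flatness, there is a finitely generated $k$-algebra $O$ with fraction field $F$ such that $OR$ is flat over $O$, with geometrically integral fibres, and $p_0,\dots,p_N$ are linearly independent in every fibre.

Call $E$ good if $O\subset\OO_{2,E}$. Almost all places are good. For good $E$, flatness identifies $T_E=OR\otimes_O\OO_{2,E}$ with the subring of $FR\otimes_F\Omega((z))((s))$ generated by $R$ and $\OO_{2,E}$. Since $\sigma R=R$, it follows that
$$
\sigma^mT_{\sigma^{-m}E}=T_E
$$
whenever $E$ and $\sigma^{-m}E$ are both good.

Let $\varpi$ be a prime element of $\OO_{2,E}$. It remains prime in the noetherian domain $T_E$, so it defines a discrete valuation $w$ on $\Frac T_E$. By independence in the fibre,
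$$
w\Big(\sum x_ip_i\Big)=\min_iw(x_i)\qquad\text{for }x_i\in\Frac\OO_{2,E}.
$$
By transport from $\sigma^{-m}E$, the same formula holds with $\sigma^mp_i$ in place of $p_i$. But the vector $(\sigma^mp_i)_i$ is a scalar multiple of $\mathsf A_m(p_i)_i$. So $\mathsf A_m$ is a power of $\varpi$ times a matrix which is invertible over the localization of $\OO_{2,E}$ at $\varpi$. Scalar matrices act trivially on $W$, and $\varpi$ is arbitrary. Hence the matrix of $\sigma^m$ on $W$ lies in $GL(\OO_{2,E})$. This proves the claim.

By Proposition \ref{trivial}, after an enlargement $W\otimes\KK_2$ has a basis of fixed vectors. The Veronese image of $u$ is the generic point of a geometrically integral projective variety $Y$ over $F$, with function field $F'$. Its ideal in $\Sym W$ is stable under $\sigma$. Over $\KK_2$ this ideal is therefore spanned by fixed vectors. So $Y_{\KK_2}$ comes from a geometrically integral variety $Y_0$ over $\kappa$, and we obtain an equivariant embedding
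$$
F'\longrightarrow\Frac\big(\KK_2\otimes_\kappa\kappa(Y_0)\big),
$$
where $\sigma$ acts trivially on $\kappa(Y_0)$. By Lemma \ref{closure}(i), $\Frac(\Omega\otimes_\kappa\kappa(Y_0))$ is an extension of weighted fields. After passing to a closed extension of it, the target above embeds in the new field $\KK_2$. The lemma follows by induction on $j$.
\end{proof}

\subsection{The contradiction}

Identify $k(X)$ with its image in $\KK_2$. Since $R$ is finitely generated, it lies in $\OO_{2,E}$ for almost all $E$. Since $\sigma R=R$ and all orbits of places are infinite, $R\subset\Gamma$.

By \eqref{global}, taking the constant term is a ring homomorphism $R\to\Omega$. Its kernel $I$ is stable under $\sigma$, and consists of series of positive order in $s$.

Suppose that $I\ne0$, and let $i>0$ be the least order in $s$ of an element of $I$. The coefficients of $s^i$ in elements of $I$ form a module over $R/I\subset\Omega$. This module is finitely generated, because $R$ is noetherian. So the orders in $z$ of its elements are bounded below. But by \eqref{drift}, $\sigma^{-m}$ lowers these orders by $mi$. This is impossible, so $I=0$.

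Now let $f\in L^*$, and write $fQ=P$ with $P,Q\in R$ nonzero. Taking constant terms gives $f=P_0/Q_0$. By \eqref{global}, $P_0$ and $Q_0$ have zero divisor. Hence every element of $L^*$ has zero divisor. This is absurd, since $L$ has at least one place. All steps are therefore linear, and Theorem \ref{main} is proved. \qed

\section{Proof of Corollary \ref{orbits}}

Take a linear tower for $\sigma=(\Phi^m)^*$. A function fixed by a power of $\Phi^*$ is algebraic over $k(X)^\Phi=k$, so it is constant. We first treat one step, by an argument of Picard--Vessiot type; compare \cite{KM}.

Let $F'=F(u)$ be a step, and let $Y\subset\PP^N_F$ be the variety with generic point $u$. Call a closed subvariety of $Y$ periodic if it is stable under a power of the semilinear map defined by $\mathsf A$. Choose periodic subvarieties $Z_1,\dots,Z_l$ such that the stabilizer $G\subset PGL_{N+1}$ of $(Y,Z_1,\dots,Z_l)$ is minimal. Then $G$ preserves every periodic subvariety.

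Let $p$ be the $F$-point defined by $(Y,Z_1,\dots,Z_l)$ in a product of Hilbert schemes. Let $Q$ be the Zariski closure over $k$ of $PGL_{N+1}\cdot(p,u)$. An invariant rational function on $Q$ is defined at $(p,u)$. Its value there is fixed by a power of $\sigma$, so the function is constant. By Rosenlicht's theorem \cite{Ro}, $Q$ has an open orbit, and this orbit contains $(p,u)$.

It follows that $G$ has a dense open orbit $Y^\circ$ in $Y$. Every proper periodic subvariety is disjoint from $Y^\circ$. Also, $Y$ is geometrically unirational. Applying \cite{GHS} along the tower shows that $X$ is birational to a rationally connected projective variety.

Let $B_i$ be the model of $F_i$ given by the coordinates of the first $i$ steps. Choose a dense open set $X^\circ\subset X$ on which all these coordinates are regular. Shrink it so that, for each $i$, its points above the generic point of $B_i$ map into the corresponding $Y^\circ$.

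Let $Z$ be a periodic irreducible subvariety of $X$ which meets $X^\circ$. If $Z$ dominates $B_i$, then its image in the generic fibre of $B_{i+1}\to B_i$ is periodic and meets $Y^\circ$. So $Z$ dominates $B_{i+1}$. By induction, $Z=X$.

Finally, the closure of an orbit of an automorphism has periodic irreducible components. So every point of $X^\circ$ has a dense orbit. \qed

\section{Proof of Corollary \ref{dme}}

Let $Z\subset\operatorname{Spec}R$ be a closed set whose $l$ irreducible components are permuted cyclically by $\sigma$. By \cite[Section 3]{BRS}, it suffices to show that $Z$ has either finitely many or uncountably many maximal proper subsets of the same kind. Let $X$ be a component of $Z$, and let $\Phi$ be the automorphism of $X$ induced by $\sigma^l$.

We first check that $\lambda_1(\Phi)=1$. Let $V\ni1$ be a finite-dimensional generating subspace of $\OO(X)$, and put $V_j=(\Phi^j)^*V$. Finite Gelfand--Kirillov dimension implies that $\dim(V_0V_1\cdots V_m)$ grows at most polynomially.

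Let $d_j$ be the largest pole order of an element of $V_j$ along the boundary divisors of a normal compactification. It is comparable to $\deg\Phi^j$, and $d_{j+1}\le Cd_j$ for a constant $C$. Suppose that $\lambda_1(\Phi)>1$. Then we can select at least $cm$ indices $j\le m$, for some $c>0$ and all large $m$, such that $d_j$ at least doubles from one selected index to the next and is attained on the same boundary divisor.

Choose functions realizing these pole orders. The products of their subfamilies have distinct pole orders, so they are linearly independent. This gives $\dim(V_0\cdots V_m)\ge2^{cm}$, a contradiction.

If $n(\Phi)>0$, then $Z$ has uncountably many maximal subsets of the required kind, by \cite[Theorem 1.2]{BRS}. If $n(\Phi)=0$, Corollary \ref{orbits} shows that the union of the proper periodic subvarieties of $X$ is not dense. The closure of this union is invariant, so the maximal subsets are the finitely many orbits of its components. \qed

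\section{An automorphism of $k^3$ with one invariant}\label{secmarkov}

Bonnet \cite{Bo} asked whether every automorphism of $k^3$ with $n(\Phi)=1$ is birationally conjugate to one that fixes the first coordinate. The classical Fibonacci trace map is a counterexample. The Brauer class used below is known from the arithmetic of Markoff surfaces \cite{CWX}.

\begin{prop}
Let $\Phi(x,y,z)=(xy-z,x,y)$ and $t=x^2+y^2+z^2-xyz$. Then $k(x,y,z)^\Phi=k(t)$, and $k(x,y,z)$ is not purely transcendental over $k(t)$. In particular, $\Phi$ is not birationally conjugate to a map that fixes a coordinate.
\end{prop}

\begin{proof}
Direct computation shows that $t$ is invariant. The surface $t=4$ is parametrized by
$$
(x,y,z)=(uv+u^{-1}v^{-1},\;v+v^{-1},\;u+u^{-1}).
$$
There $\Phi$ lifts to the monomial map $(u,v)\mapsto(v,uv)$. Its matrix has no root of unity as an eigenvalue, so it has no nonconstant invariant.

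If $n(\Phi)\ge2$, the restriction of the valuation $\ord_{t-4}$ to the field of invariants would have a residue field transcendental over $k$. This would give a nonconstant invariant on the surface $t=4$. So $n(\Phi)=1$.

Put $F=k(t)$. The identity
$$
(2y-xz)^2-(x^2-4)z^2=4(t-x^2)
$$
shows that $k(x,y,z)$ is the function field of a smooth conic over $F(x)$, with quaternion class $\xi=(x^2-4,\,t-x^2)$. Hence $F$ is algebraically closed in $k(x,y,z)$, and $k(x,y,z)^\Phi=F$.

Consider the class $\eta=(x^2-4,\,t-4)$. Let $w$ be a discrete valuation of $k(x,y,z)$, trivial on $F$. The class $\eta$ can ramify at $w$ only if $w(x^2-4)$ is odd. In that case $x$ reduces to $\pm2$, so $\eta$ has the same residue as $\xi$. Since $\xi$ vanishes on the conic, $\eta$ is unramified at every such $w$.

The kernel of $\mathrm{Br}\,F(x)\to\mathrm{Br}\,k(x,y,z)$ is $\{0,\xi\}$. On the $x$-line, $\eta$ ramifies at $x=2$, and $\eta+\xi$ ramifies at $x^2=t$. So $\eta$ is a nonconstant unramified class of $k(x,y,z)$ over $F$. A purely transcendental extension has no such class.

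If $\Phi$ fixed the first element of a birational coordinate system $(f,g,h)$, then we would have $k(f)=F$ and $k(x,y,z)=F(g,h)$. This has just been excluded.
\end{proof}

\end{document}
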